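\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\defn}[1]{\textbf{\textit{#1}}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\bx}{box}

\title{Covering Space Thinly by Translates of a Single\\ Convex Polytope is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix a dimension $d\ge19$ and a rational number $q$ with $1<q<21/20$. We show that no algorithm can decide whether translates of a given convex polytope cover $\R^d$ with density at most $q$. The problem is co-RE-complete, even for centrally symmetric polytopes. The proof encodes Wang tiling by convex constraints on the differences of a torus-valued function, then by a pair of cube tilings, and finally by one polytope whose planar sections lie in a fixed octagon. The condition $q>1$ is optimal: for $q=1$, the Venkov--McMullen theorem decides the problem in every dimension.
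\end{abstract}

\section{Introduction}

How thinly can translated copies of a convex polytope $K$ cover $\R^d$? Can an algorithm tell whether the answer is at most a given number $q$? We prove that it cannot, already for $d=19$ and any fixed rational $q$ slightly above $1$.

To make the question precise, let $N(L)$ be the least number of translates of $K$ that cover $[0,L]^d$. The \defn{translative covering density} of $K$ \cite{Rogers} is
\[
\vartheta(K)=\rho(K)\vol K,\qquad\text{where}\quad \rho(K)=\lim_{L\to\infty}N(L)/L^d.
\]
Polytopes are given by their vertices, which have rational coordinates.

Table~\ref{tab:related} summarizes what is known. We have $\vartheta(K)=1$ exactly when $K$ tiles by translations, and Venkov \cite{Venkov} and McMullen \cite{McMullen} characterized such polytopes by a finite test on their faces. For a centrally symmetric polygon, Fejes T\'oth \cite{FT} and Bambah and Rogers \cite{BR} showed that a lattice covering is optimal, and its density can be read off from a largest inscribed triangle. In higher dimensions, there are algorithms for the covering radius of a polytope with respect to a given lattice \cite{CMNS} and for approximating optimal lattice coverings by balls \cite{SV}.

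Bollob\'as, Janson, and Riordan \cite{BJR} suggested that the corresponding covering problem for finite subsets of $\Z^d$ may be undecidable. Undecidability results for translates of a single shape began with Greenfeld and Tao \cite{GT}. They concern exact tilings by highly nonconvex sets, and the Venkov--McMullen theorem rules out a convex version of them. We know of no published undecidability result for the covering density of a convex body, even with the dimension as part of the input.

\begin{table}[ht]
\centering
\begin{tabular}{lccc}
\toprule
Threshold & $d=2$ & $3\le d\le18$ & $d\ge19$\\
\midrule
$q=1$ & decidable \cite{Venkov,McMullen} & decidable \cite{Venkov,McMullen} & decidable \cite{Venkov,McMullen}\\
$1<q<21/20$ & decidable \cite{FT,BR} & open & \textbf{co-RE-complete} (Thm.~\ref{thm:main})\\
\bottomrule
\end{tabular}
\caption{Deciding whether $\vartheta(K)\le q$ for a centrally symmetric convex polytope $K\subset\R^d$.}
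\label{tab:related}
\end{table}

\begin{theorem}\label{thm:main}
Fix $d\ge19$ and a rational $q$ with $1<q<21/20$. Deciding whether a convex polytope $K\subset\R^d$ satisfies $\vartheta(K)\le q$ is co-RE-complete. This remains true if $K$ is required to be centrally symmetric.
\end{theorem}

A problem is in \defn{co-RE} if an algorithm can list its negative instances. It is \defn{co-RE-complete} if, in addition, every problem in co-RE has a computable many-one reduction to it. Such a problem is equivalent to the complement of the halting problem, so it is undecidable.

The theorem is necessarily about exact comparison, because $\vartheta(K)$ can be computed to any prescribed accuracy by \eqref{eq:approx} below. We do not claim that $19$ is the least possible dimension.

\section{Proof Overview}

A \defn{Wang tile} is a unit square with colored edges. Berger \cite{Berger} proved that it is co-RE-complete to decide whether translates of tiles from a given finite set can fill the square grid with equal colors on shared edges. From such a set we compute a polytope $K\subset\R^{19}$ of volume $q$ such that $\rho(K)\le1$ exactly when a Wang tiling exists. There are four steps.

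\begin{enumerate}
\item We encode Wang tiling by a function on $\Z^5$ whose differences along $0/1$ vectors must lie in prescribed polytopes (Section~\ref{sec:diff}). Convex constraints alone would allow mixtures of tiles. Wrapping around a circle supplies three bits per site, and we use them to square a real number by averaging along a line. This forces every mixture to have variance zero. The idea of multiplying by averages of Beatty sequences comes from Kari \cite{Kari}.
\item We encode this function by two tilings of $\R^{17}$ by unit cubes (Section~\ref{sec:cubes}). The intersection of two overlapping cubes must fit in a section of one polytope $C\subset\R^{18}$.
\item We place $C$ in a facet of $D\times[0,1]^{17}$, where $D$ is a fixed octagon (Section~\ref{sec:cover}). The optimal coverings by $D$ consist of rows that can slide a little. In a covering of $\R^{19}$ with one translate per unit volume, each row carries a cube tiling, and the slide between adjacent rows selects a section of $C$.
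\item We adjust the volume and the dimension (Section~\ref{sec:main}).
\end{enumerate}

Throughout, $\one$ is the all-ones vector, $\Sigma z$ is the sum of the coordinates of $z$, and
\[
\Delta_\sigma\phi(p)=\phi(p+\sigma)-\phi(p).
\]

\section{From Wang Tiles to Difference Systems}\label{sec:diff}

A \defn{difference system} of type $(k,n)$ consists of nonempty rational polytopes
\[
S_\sigma\subset\{z\in(-\tfrac12,\tfrac12)^n:\Sigma z=0\},\qquad \sigma\in\{0,1\}^k,
\]
with $S_0=\{0\}$. A \defn{solution} is a map $\xi\colon\Z^k\to\R^n/\Z^n$ such that $\Delta_\sigma\xi(p)\in S_\sigma+\Z^n$ for all $p$ and $\sigma$.

\begin{lemma}\label{lem:wang}
From a finite set of Wang tiles we can compute a difference system of type $(5,12)$ that has a solution if and only if the tiles admit a tiling.
\end{lemma}

We first build a system with more convenient scaling and without the condition $\Sigma z=0$. We convert it in Section~\ref{sec:balance}.

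\subsection{The Rules}

We may assume that some pair of tiles matches horizontally and some pair matches vertically. Otherwise there is no tiling, and we substitute a fixed nontiling set that has such pairs.

Call the standard basis of $\Z^5$ $a,b,c,u,v$, and identify the Wang grid with $\Z u+\Z v$. A \defn{letter} is a pair $(T,\lambda)$ of a tile $T$ and a label $\lambda\in(\Z/3\Z)^2$. For $w\in\{u,v,u+v\}$, let $\mathcal R_w$ be the set of unordered pairs
\[
\{(T,\lambda),\,(T',\lambda+w)\}
\]
such that $T'$ may be placed at displacement $w$ from $T$. For $w=u+v$, this allows all $T,T'$.

Identify the letters with distinct rationals in $[0,1)$, and put
\[
\gamma(\ell)=(\ell,\ell^2,\ell^3,\ell^4),\qquad
E_w=\conv\bigl\{\tfrac12(\gamma(\ell)+\gamma(\ell')):\{\ell,\ell'\}\in\mathcal R_w\bigr\}.
\]

The unknowns are functions
\[
\mu,\nu,\beta\colon\Z^5\to\R/3\Z,\qquad F\colon\Z^5\to\R^4,\qquad f,g\colon\Z^5\to\R.
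\]
For all $p$ and all $\sigma\in\{0,1\}^5$, we require $\Delta_\sigma(\mu,\nu,\beta,F,f,g)(p)$ to have a representative in a polytope $Q_\sigma$. We set $Q_0=\{0\}$. Every other $Q_\sigma$ is the box $[-1,1]^3\times[-2,2]^6$, cut down by those of the following rules that mention $\sigma$.

\paragraph{Constant rules.}
\begin{center}
\begin{tabular}{ll}
\toprule
$\sigma$ & Required differences\\
\midrule
$b$ & $\Delta\mu=\Delta\beta=0$\\
$u,\ v$ & $\Delta\nu=0$\\
$a+b,\ a+c$ & $\Delta\nu=1$, $\Delta F=0$\\
$b+c$ & $\Delta\mu=\Delta\nu=\Delta\beta=1$, $\Delta F=0$\\
$a+u,\ a+v,\ u+v$ & $\Delta\mu=1$\\
\bottomrule
\end{tabular}
\end{center}

\paragraph{Letter rule.} The polytope $Q_a$ is the convex hull of the points
\[
\Bigl(\frac{1+r}2,\ \frac{1+s}2,\ \varepsilon,\ s\gamma(\ell),\ rs(\ell-\varepsilon),\ rs(\ell^2-\varepsilon\ell)\Bigr),
\]
where $r,s\in\{\pm1\}$, $\varepsilon\in\{0,1\}$, and $\ell$ is a letter.

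\paragraph{Pair rule.} For $\sigma=a+w$ with $w\in\{u,v,u+v\}$, we require
\[
(\Delta\nu,\Delta F)\in\conv\bigl((\{1\}\times E_w)\cup(\{0\}\times(-E_w))\bigr).
\]

Each $Q_\sigma$ is a nonempty rational polytope.

\subsection{A Tiling Gives a Solution}

Given a Wang tiling, label each tile by its position modulo $3$. For $p=(p_a,p_b,p_c,p_u,p_v)$, let $\ell$ be the letter at $(p_u,p_v)$. Define
\[
\mu=\Bigl\lfloor\frac{p_a+p_u+p_v}2\Bigr\rfloor+p_c,\qquad
\nu=\Bigl\lfloor\frac{p_a+p_b+p_c}2\Bigr\rfloor,\qquad
\beta=\lfloor p_a\ell\rfloor+p_c.
\]
Put $r=2\Delta_a\mu-1$, $s=2\Delta_a\nu-1$, and $\varepsilon=\Delta_a\beta$. Then define
\[
F=-\tfrac12s\gamma(\ell),\qquad f=rs\,(p_a\ell-\lfloor p_a\ell\rfloor),\qquad g=\ell f.
\]

The first three functions are integer-valued and all other coordinates lie in $[-1,1]$, so every difference has a representative in the box. The constant rules are immediate. Both $r$ and $s$ change sign along $a$, so
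\[
\Delta_aF=s\gamma(\ell),\qquad \Delta_af=rs(\ell-\varepsilon),\qquad \Delta_ag=rs(\ell^2-\varepsilon\ell).
\]
This is the letter rule. Finally, let $\ell'$ be the letter at displacement $w$. Then $\Delta_{a+w}\nu=(1+s)/2$ and $\Delta_{a+w}F=\frac s2(\gamma(\ell)+\gamma(\ell'))$, which gives the pair rule.

\subsection{A Solution Gives a Tiling}

\paragraph{Bits.} Let $\phi$ be one of $\mu,\nu,\beta$. By the letter rule, $\Delta_a\phi(p)$ has a representative $\delta\in[0,1]$. By the rule for $b+c$, we have $\Delta_{a+b+c}\phi(p)=\delta+1$. This must lie in $[-1,1]$ modulo $3$, so $\delta\in\{0,1\}$. We can therefore define functions
\[
r=2\Delta_a\mu-1\in\{\pm1\},\qquad s=2\Delta_a\nu-1\in\{\pm1\},\qquad \varepsilon=\Delta_a\beta\in\{0,1\}.
\]

The three bits form a vertex of $[0,1]^3$, so the convex combination in the letter rule uses only points with those same bits. Hence $G=s\Delta_aF$ is, at each site, the mean of $\gamma$ under a probability distribution on the letters, and
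\begin{equation}\label{eq:acc}
\Delta_af=rs(G_1-\varepsilon),\qquad \Delta_ag=rs(G_2-\varepsilon G_1).
\end{equation}

\paragraph{Signs.} We have
\[
2a=(a+b)+(a+c)-(b+c)=(a+u)+(a+v)-(u+v).
\]
The constant rules thus give $\Delta_{2a}\mu=\Delta_{2a}\nu=1$ and $\Delta_{2a}F=0$. So $r$, $s$, and $\Delta_aF$ change sign along $a$.

Whenever $\Delta_\sigma\phi$ is constant, $\Delta_a\phi$ is invariant along $\sigma$. Hence $r$ and $\varepsilon$ are invariant along $b$, and $s$ is invariant along $u$ and $v$. Also $s$ and $\Delta_aF$ are invariant along $a+b$, so they change sign along $b$. In particular, $G$ is invariant along $a$ and $b$, while $rs$ is invariant along $a$ and changes sign along $b$.

\paragraph{Letters.} By \eqref{eq:acc}, $\Delta_af$ and $\Delta_ag$ change sign along $b$. Therefore
\[
\Delta_bf(p+Ma)-\Delta_bf(p)=-2r(p)s(p)\sum_{i=0}^{M-1}\bigl(G_1(p)-\varepsilon(p+ia)\bigr).
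\]
The left side has absolute value at most $4$. So the average of $\varepsilon(p+ia)$ over $0\le i<M$ tends to $G_1(p)$. The same computation for $g$ shows that this average, multiplied by $G_1(p)$, tends to $G_2(p)$. Thus $G_2=G_1^2$. The distribution on letters has variance zero, and $G(p)=\gamma(\ell(p))$ for a single letter $\ell(p)$.

\paragraph{Neighbors.} Let $w\in\{u,v,u+v\}$. Since $\Delta_{a+w}\nu=\Delta_a\nu\in\{0,1\}$, the pair rule at $p$ and at $p+a$ says that
\[
s(p)\bigl(F(p+a+w)-F(p)\bigr)\qquad\text{and}\qquad s(p)\bigl(F(p+a)-F(p+w)\bigr)
\]
both lie in $E_w$. So does their midpoint, which is $\frac12(G(p)+G(p+w))$.

Write $\ell=\ell(p)$ and $\ell'=\ell(p+w)$. We use the standard neighborliness argument for the moment curve \cite{Gale}. The polynomial $(x-\ell)^2(x-\ell')^2$ is an affine function of $\gamma(x)$. This affine function is nonnegative on the curve and vanishes at the midpoint above. So some pair in $\mathcal R_w$ is contained in $\{\ell,\ell'\}$. Every such pair has two distinct letters, and therefore $\{\ell,\ell'\}\in\mathcal R_w$.

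Now restrict to the plane $\Z u+\Z v$. Along an edge of direction $w$, the label changes by $\pm w$. In a triangle with edge directions $u,v,u+v$, the relation $\pm u\pm v=\pm(u+v)$ modulo $3$ forces the three signs to agree. These triangles are connected through shared edges, so all signs agree. After replacing $\ell(p)$ by $\ell(-p)$ if necessary, they are all positive. Since $w\ne-w$ modulo $3$, membership in $\mathcal R_u$ and $\mathcal R_v$ now says that adjacent tiles match. We have a Wang tiling.

\subsection{Balancing the Coordinates}\label{sec:balance}

Write $\psi=(F,f,g)\in\R^6$. Let $S_\sigma\subset\R^{12}$ be the image of $Q_\sigma$ under the injective linear map
\[
(\mu,\nu,\beta,\psi)\longmapsto
\Bigl(\frac\mu3,\ \frac\nu3,\ \frac\beta3,\ \frac{\psi}{100},\ -\frac\mu3,\ -\frac\nu3,\ -\frac\beta3-\frac{\Sigma\psi}{100}\Bigr).
\]
The coordinates of an image point sum to zero and have absolute value at most $\frac13+\frac{12}{100}<\frac12$. So the $S_\sigma$ form a difference system, and the map takes solutions of the rules to solutions of this system.

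Conversely, a solution $\xi$ determines, for each $p$ and $\sigma$, a unique point of $Q_\sigma$ that maps to $\Delta_\sigma\xi(p)$. Let $\delta_\sigma(p)\in[-2,2]^6$ be its last six coordinates. If $\sigma$ and $\sigma'$ have disjoint supports, then
\[
\delta_{\sigma+\sigma'}(p)=\delta_\sigma(p)+\delta_{\sigma'}(p+\sigma)
\]
holds modulo $100$, and hence exactly. It follows that $\delta_\sigma=\Delta_\sigma\psi$ for some $\psi\colon\Z^5\to\R^6$. Together with $(\mu,\nu,\beta)=3(\xi_1,\xi_2,\xi_3)$, this function satisfies the rules. This proves Lemma~\ref{lem:wang}.\qed

\section{From Difference Systems to Cube Tilings}\label{sec:cubes}

Let $P=[0,1]^m$. A \defn{cube tiling} is a set $A\subset\R^m$ such that the cubes $\alpha+P$, $\alpha\in A$, cover $\R^m$ with disjoint interiors. If one cube tiling contains another, the two are equal.

Let $C\subset\R\times P$ be a polytope, and call its first coordinate the \defn{height}. A vector $t\in(-1,1)^m$ \defn{fits at height $h$} if
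\[
\{h\}\times\bigl(P\cap(P+t)\bigr)\subseteq C.
\]
The \defn{offsets} of a pair of cube tilings $A,B$ are the vectors in $(B-A)\cap(-1,1)^m$. The pair is \defn{compatible} if each offset fits at some height.

\begin{lemma}\label{lem:cubes}
Given a difference system of type $(k,n)$ and a rational $\kappa>0$, put $m=k+n$. We can compute a rational polytope $C\subseteq[-\kappa m/2,\kappa m/2]\times P$ with the following properties.
\begin{enumerate}
\item[(a)] If the system has a solution, there is a cube tiling $A$ such that every offset $t$ of the pair $A,\ A-\frac12\one$ fits at height $\kappa\Sigma t$.
\item[(b)] If a compatible pair exists, the system has a solution.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $T_\sigma=\frac12\one+(\{0\}^k\times S_\sigma)\subset(0,1)^m$. Every point of $T_\sigma$ has coordinate sum $m/2$. Write the vertices of $P$ as $e=(\sigma,\zeta)\in\{0,1\}^k\times\{0,1\}^n$, and put $h_e=\kappa(\Sigma e-m/2)$. Let $\bx(e,\tau)$ be the axis-parallel box with opposite corners $e$ and $\tau$. Define
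\[
C=\conv\bigcup_{e=(\sigma,\zeta)}\ \bigcup_{\tau\in T_\sigma}\{h_e\}\times\bx(e,\tau).
\]
The vertices of $\bx(e,\tau)$ are affine in $\tau$, so it suffices to let $\tau$ range over the vertices of $T_\sigma$. Thus $C$ is a computable rational polytope. We will use that, for $\tau\in(0,1)^m$,
\begin{equation}\label{eq:box}
t=\tau+e-\one\quad\Longrightarrow\quad P\cap(P+t)=\bx(e,\tau).
\end{equation}

\emph{Proof of (a).} Given a solution $\xi$, take
\begin{equation}\label{eq:graph}
A=\{(p,z)\in\Z^k\times\R^n: z\equiv\xi(p)\pmod{\Z^n}\}.
\end{equation}
The first $k$ coordinates of an offset $t$ are $\sigma-\frac12\one$ for some $\sigma\in\{0,1\}^k$. Modulo $\Z^m$, the offset equals some $\tau\in T_\sigma$. Hence $t=\tau+e-\one$ for a vertex $e=(\sigma,\zeta)$. By \eqref{eq:box}, $t$ fits at height $h_e=\kappa\Sigma t$.

\emph{Proof of (b).} A generating box $\bx(e,\tau)$ meets a face $\Phi$ of $P$ only if $e\in\Phi$. The part of $C$ over $\Phi$ is the convex hull of the parts of the generators over $\Phi$. In particular, the only height over a vertex $e$ is $h_e$. We also get the following.
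\begin{itemize}
\item[$(*)$] Suppose that $h_e$ is strictly least, or strictly greatest, among the heights of the vertices of $\Phi$. Then every $z\in\Phi$ with $(h_e,z)\in C$ lies in the convex hull of the generating boxes for $e$.
\end{itemize}

Let $A,B$ be compatible, and fix $\alpha\in A$. The cubes of $B-\alpha$ cut $P$ into \defn{pieces} $P\cap(P+t)$, where $t$ is an offset. Each piece contains a vertex $e$ of $P$, so it fits at height $h_e$. If some $t_i$ were zero, the piece would contain two adjacent vertices, which have different heights. So the piece is $\bx(e,\tau)$, with $\tau\in(0,1)^m$ and $t=\tau+e-\one$. The pieces cover $P$, so every vertex $e$ occurs.

\emph{Side lengths.} Let $e=(\sigma,\zeta)$, and suppose that $i\le k$ or $\sigma=0$. All generating boxes for $e$ then have length $\frac12$ in direction $i$. Apply $(*)$ to the edge of $P$ at $e$ in that direction. It shows that the piece at $e$ has length at most $\frac12$ in direction $i$.

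Take a generic line in direction $i$ through this piece. The cubes of $B-\alpha$ cut the line into unit intervals, so it meets at most two pieces. Their vertices differ only in coordinate $i$, so the bound $\frac12$ applies to both. Their lengths sum to $1$, and hence $\tau_i=\frac12$.

\emph{The shape of $A$.} The pieces with $\sigma=0$ give $\alpha+(0,\zeta)-\frac12\one\in B$ for all $\zeta\in\{0,1\}^n$. This holds for every $\alpha\in A$, so $A+(0,\zeta)-\frac12\one=B$. Therefore $B=A-\frac12\one$, and $A$ is invariant under $\{0\}^k\times\Z^n$.

The cubes of one orbit of this group fill the whole column above a unit cube of $\R^k$. So the projection $A'$ of $A$ to $\R^k$ is a cube tiling, with exactly one orbit above each of its points. The pieces with general $\sigma$ give $A'+\sigma\subseteq A'$, hence $A'+\sigma=A'$. Thus $A'$ is a translate of $\Z^k$. After a translation, $A$ has the form \eqref{eq:graph} for some map $\xi$.

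\emph{The constraints.} Fix $\sigma$, and let $\alpha$ lie above $p\in\Z^k$. The pieces at the vertices $(\sigma,\zeta)$ all have the same inner corner $\tau\in(0,1)^m$, namely
\[
\tau\equiv\tfrac12\one+(0,\Delta_\sigma\xi(p))\pmod{\Z^m}.
\]
On the face $\{\sigma\}\times[0,1]^n$, the vertex $(\sigma,0)$ has strictly least height. By $(*)$ and the convexity of $T_\sigma$, some $\tau'\in T_\sigma$ satisfies $\tau\le\tau'$ coordinatewise. The vertex $(\sigma,\one)$ has strictly greatest height, so some $\tau''\in T_\sigma$ satisfies $\tau''\le\tau$. Since $\Sigma\tau''=\Sigma\tau'$, the three points coincide. Thus $\tau\in T_\sigma$, and $\xi$ is a solution.
\end{proof}

\section{From Cube Tilings to Coverings}\label{sec:cover}

\subsection{The Octagon}

Put $\eta=3/40$, and define
\[
R=[-\tfrac12,\tfrac12]\times[-\tfrac13,\tfrac13],\qquad
D=\conv\bigl(R\cup\{(\pm\eta,\pm\tfrac23)\}\bigr).
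\]
The octagon $D$ has area $1+2\eta/3=21/20$.

\begin{lemma}\label{lem:triangle}
Every triangle in $D$ has area at most $\frac12$. A triangle of area $\frac12$ in $D$ has a horizontal side of length $1$ and vertical extent $1$.
\end{lemma}

\begin{proof}
First consider triangles on the vertices of $D$. Setting $\eta=0$ gives an affinely regular hexagon of area $1$. Its two triangles on alternate vertices have area $\frac12$, and all other vertex triples span area at most $\frac13$. Restoring $\eta$ changes each area by at most $3\cdot\frac12\cdot\frac43\eta=2\eta<\frac16$, and it does not change the areas of the alternate triangles. So the maximum is $\frac12$, and it is attained exactly by
\[
\conv\{(-\tfrac12,-\tfrac13),\ (\tfrac12,-\tfrac13),\ (\pm\eta,\tfrac23)\}
\]
and the negatives of these triangles.

For a general triangle, write each corner as a convex combination of vertices of $D$. Signed area is affine in each corner, which gives the bound. In the case of equality, every vertex triple of positive weight is a maximizer. The only way to change one vertex of a maximizer and obtain another is to change the sign of $\eta$. So two corners of the triangle are the ends of a horizontal side of $R$, and the third lies on the opposite horizontal side of $D$.
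\end{proof}

A \defn{row stack} is a planar set of the form $\{(x_j+i,\ y_0+j):i,j\in\Z\}$, with no repeated points. A random locally finite multiset is \defn{stationary} if its law is invariant under all translations. Its \defn{intensity} is the expected number of points per unit volume.

The next lemma is the equality case, for $D$, of the triangle method of Bambah and Rogers \cite{BR}. We state it for stationary coverings because they have no defects of density zero.

\begin{lemma}\label{lem:rows}
Let $Y$ be a stationary random multiset in $\R^2$ of intensity at most $1$, with $D+Y=\R^2$ almost surely. Then $Y$ is almost surely a row stack.
\end{lemma}

\begin{proof}
Let $Y'$ be $Y$ without repetitions, and let $\lambda\le1$ be its intensity. For $\delta>0$, choose a smooth, strictly convex body $E=-E$ with $D\subseteq E\subseteq(1+\delta)D$.

We use the Delaunay subdivision of $Y'$ for the norm with unit ball $E$; see \cite{AKL}. Call a ball empty if its interior misses $Y'$. Since $E+Y'=\R^2$, every empty ball has radius at most $1$. For each empty ball with at least three points of $Y'$ on its boundary, take the convex hull of those points. These polygons form a face-to-face subdivision of the plane with vertex set $Y'$. (They do not overlap because two distinct circles of the norm meet in at most two points. They leave no gap because an empty ball through an edge can be pushed to either side until it meets another point.)

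Triangulate each polygon from its lexicographically least vertex. This gives a stationary triangulation in which every triangle lies in a translate of $(1+\delta)D$. Angles sum to $\pi$ in each triangle and to $2\pi$ at each vertex, so the triangles have intensity $2\lambda$.

Define the \defn{deficit} of a triangle as $(1+\delta)^2/2$ minus its area. It is nonnegative by Lemma~\ref{lem:triangle}. The expected deficit per unit area is $\lambda(1+\delta)^2-1$. Letting $\delta\to0$ gives $\lambda=1$, so $Y=Y'$ almost surely, and the expected deficit per unit area is $O(\delta)$.

Now take $\delta=2^{-i}$ for $i=1,2,\dots$. These expectations are summable. So almost surely, for every disc, the total deficit of the triangles meeting that disc tends to zero. Only finitely many triangles of bounded diameter with vertices in $Y$ meet a given disc. A diagonal subsequence of the triangulations therefore converges to a triangulation with vertex set $Y$ in which every triangle has area $\frac12$ and lies in a translate of $D$.

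By Lemma~\ref{lem:triangle}, each triangle has a horizontal unit side and spans a horizontal strip of width $1$. Two triangles that share a nonhorizontal side span the same strip. Hence the triangles fill complete strips, and their vertices have spacing $1$ along each boundary line. Thus $Y$ is a row stack.
\end{proof}

\subsection{The Polytope}

Take $C$ from Lemma~\ref{lem:cubes}, with $\kappa m/2\le\eta$. In $\R^2\times\R^m$, with coordinates $(x,y,z)$, put
\begin{align*}
C^+&=\{(h,\tfrac23,z):(h,z)\in C\},\\
C^-&=\{(-h,-\tfrac23,\one-z):(h,z)\in C\},\\
K_0&=\conv\bigl((R\times P)\cup C^+\cup C^-\bigr).
\end{align*}
The polytope $K_0$ is symmetric about $(0,0,\frac12\one)$.

\begin{lemma}\label{lem:cover}
Let $K$ be a convex body with $K_0\subseteq K\subseteq D\times P$ and $K\cap\{y=\frac23\}=C^+$. Then $\rho(K)\le1$ if and only if the difference system has a solution.
\end{lemma}

\begin{proof}
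\emph{A solution gives a covering.} Take $A$ from Lemma~\ref{lem:cubes}(a), and put
\[
X=\bigl\{(i+\tfrac j2+\kappa\Sigma\alpha,\ j,\ \alpha): i,j\in\Z,\ \alpha\in A-\tfrac j2\one\bigr\}.
\]
This set has one point per unit volume. We show that $K+X$ is the whole space.

Fix $z$ on no boundary of a cube of the tilings $A-\frac j2\one$. Let $\alpha_j+P$ be the cube of the $j$th tiling that contains $z$, and put $x_j=\frac j2+\kappa\Sigma\alpha_j$. In the plane $\R^2\times\{z\}$, the rectangles $R+(x_j+i,j)$ cover the strips $|y-j|\le\frac13$.

Consider the gap between strips $j$ and $j+1$. The offset $t=\alpha_{j+1}-\alpha_j$ fits at height $h=\kappa\Sigma t$, and $x_{j+1}=x_j+\frac12+h$. Both $z-\alpha_j$ and $\one-(z-\alpha_{j+1})$ lie in $P\cap(P+t)$. By the definitions of $C^+$ and $C^-$:
\begin{itemize}
\item the section of the translate at $(x_j+i,j)$ contains $(x_j+i+h,\ j+\frac23)$, where two rectangles of row $j+1$ meet;
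\item the section of the translate at $(x_{j+1}+i,j+1)$ contains $(x_{j+1}+i-h,\ j+\frac13)$, where two rectangles of row $j$ meet.
\end{itemize}
By convexity, each section contains the triangle joining this point to the facing side of its own rectangle. These triangles tile the gap. So the plane is covered for a dense set of $z$. Since $K+X$ is closed, it is the whole space.

\emph{A covering gives a solution.} Suppose that $\rho(K)\le1$. For each $L$, repeat an optimal covering of $[0,L]^{m+2}$ periodically, and shift it uniformly at random. The resulting stationary multisets have intensities tending to $\rho(K)$. Bounded intensity makes their laws tight in the vague topology on counting measures, and covering by the compact set $K$ is a closed condition. A subsequential limit is therefore a stationary multiset $X$, of intensity at most $1$, such that $K+X$ is almost surely the whole space.

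For $z\in\R^m$, consider the multiset
\[
Y_z=\{(x,y):(x,y,\alpha)\in X,\ z\in\alpha+P\}.
\]
It is stationary, and its intensity is at most $1$ because $\vol P=1$. Also $D+Y_z=\R^2$, because $K\subseteq D\times P$. By Lemma~\ref{lem:rows} and Fubini's theorem, we can fix an outcome $X$ for which $Y_z$ is a row stack for almost every $z$.

Let $A$ consist of the $z$-parts of the points of $X$ whose planar part lies in $[0,1)^2$. Define $B$ in the same way from $[0,1)\times[1,2)$. A row stack meets each of these squares exactly once, so $A$ and $B$ are cube tilings. By Lemma~\ref{lem:cubes}(b), it remains to show that they are compatible.

Let $(x,y,\alpha)$ and $(x',y',\alpha')$ be points of $X$ that give overlapping cubes of $A$ and $B$. Take $z$ in the overlap such that $Y_z$ is a row stack. Then $y'=y+1$. Consider a point $J=(x'-\frac12+i,\ y+\frac23)$, where $i\in\Z$.

The points just below $J$ lie in no translate of $D$ from the row of $(x',y')$, because the horizontal chords of $D$ below $R$ are shorter than $1$. The only other row within reach is that of $(x,y)$. By closedness, $(J,z)$ lies in a translate of $K$ from that row. It then lies in the copy of $C^+$ in this translate, so $J$ is within horizontal distance $\eta$ of the corresponding point of $Y_z$.

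Both rows have spacing $1$, and $\eta<\frac12$. So for a suitable $i$, the translate in question is the one at $(x,y,\alpha)$. Hence $(h,z-\alpha)\in C$, where $h$ is the representative of $x'-x-\frac12$ modulo $1$ in $[-\eta,\eta]$. This $h$ does not depend on $z$. Since $C$ is closed, the inclusion holds on the whole overlap. Thus $\alpha'-\alpha$ fits at height $h$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

\subsection{Hardness in Dimension 19}

Given Wang tiles, apply Lemmas~\ref{lem:wang} and~\ref{lem:cubes} with $m=5+12=17$, and form $K_0\subset\R^{19}$. It lies in the product of $P$ with the octagon in which $\eta$ is replaced by $\kappa m/2$. So $\vol K_0\le1+\kappa m/3$. Choose $\kappa$ to make this bound less than $q$. Then also $\kappa m/2<\eta$.

We now enlarge $K_0$ to volume exactly $q$. For this paragraph, put the origin at the center of symmetry. Since $\vol(D\times P)=21/20>q$, there is a rational $\theta\in(0,1)$ such that $\theta(D\times P)$ has volume greater than $q$. Add the antipodal pairs of its vertices to $K_0$ one at a time, taking convex hulls. Stop just before the volume reaches $q$. Let $K_1$ be the current polytope and $\pm w$ the next pair. The polytope $\conv(K_1\cup\{\pm\lambda w\})$ consists of $K_1$ and the pyramids over the facets visible from $\pm\lambda w$. Its volume is a continuous, piecewise linear function of $\lambda\in[0,1]$ with rational coefficients. We can therefore compute a rational $\lambda$ for which the volume is $q$. Call the result $K$.

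The polytope $K$ is rational and centrally symmetric. All added points lie in the interior of $D\times P$, so $K$ satisfies the hypotheses of Lemma~\ref{lem:cover}. Therefore
\[
\vartheta(K)\le q\iff\rho(K)\le1\iff\text{the Wang tiles admit a tiling}.
\]

\subsection{Higher Dimensions}

For $d>19$, use $K'=K\times[0,1]^{d-19}$, which also has volume $q$. Products of coverings give $\rho(K')\le\rho(K)$. Conversely, every section of a covering by $K'$ parallel to $\R^{19}$ is a covering by $K$. Averaging the number of translates over these sections gives $\rho(K')\ge\rho(K)$. Hence $\vartheta(K')=\vartheta(K)$.

\subsection{Membership in Co-RE}

Let $K\subset\R^d$ be any rational polytope, contained in an axis-parallel cube of integer side $W$. For every positive integer $L$,
\begin{equation}\label{eq:approx}
\frac{N(L)}{(L+W)^d}\le\rho(K)\le\frac{N(L)}{L^d}.
\end{equation}
The upper bound comes from repeating a covering of $[0,L]^d$. For the lower bound, place a cube of side $L$ uniformly at random inside an optimally covered cube of side $M\to\infty$. It always meets at least $N(L)$ translates, and on average it meets at most $(\rho(K)+o(1))(L+W)^d$ of them.

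Whether a given number of translates can cover $[0,L]^d$ is a first-order statement about the ordered field of real numbers. Such statements are decidable by Tarski's theorem \cite{Tarski}, so $N(L)$ is computable. The lower bound in \eqref{eq:approx} tends to $\rho(K)$. Thus $\vartheta(K)>q$ exactly when $N(L)\vol K>q(L+W)^d$ for some $L$, and an algorithm can search for such an $L$. This completes the proof of Theorem~\ref{thm:main}.\qed

\end{document}
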